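\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\ml}{\mathcal}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-concentration and rigidity on Zoll manifolds]{Non-concentration of eigenfunctions and rigidity on Zoll manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which closed geodesics of a Zoll manifold can carry mass of high-frequency eigenfunctions. On a compact rank-one symmetric space, we prove that every non-constant smooth potential produces an open set of geodesics that no quantum limit charges. We prove the same for the Laplacian of every non-round real-analytic Zoll metric on $\IS^2$, and of every smooth Zoll metric on $\IS^2$ that is not round to infinite order along any geodesic. As an application, a real-analytic metric on $\IS^2$ whose eigenvalues have multiplicities $1,3,5,\dots$ has constant curvature. This answers a question of Yau in the analytic category.
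\end{abstract}

\maketitle

\section{Introduction}

This article deals with eigenfunctions of Schr\"odinger operators on \emph{Zoll manifolds}, that is, closed connected Riemannian manifolds $(M,g)$ all of whose geodesics are closed. We consider two families: the compact rank-one symmetric spaces (CROSS) of dimension $d\geq2$, and the Zoll metrics on $\IS^2$. The second family is infinite dimensional and contains metrics without any symmetry~\cite{Gu76}. In both cases the geodesics are simple and have a common length~\cite{Be78,GG81}, which we normalize to be $2\pi$.

Given $V\in\ml{C}^\infty(M,\IR)$, we study the solutions of
\begin{equation}\label{e:eigen}
\left(-\tfrac12\Delta_g+V\right)u=\lambda^2u,\qquad\|u\|_{L^2(M)}=1,
\end{equation}
as $\lambda\to\infty$. The eigenvalues gather in clusters~\cite{DuGu75,We77,CdV79}, whose internal structure is governed by an effective Hamiltonian on the space of geodesics. When this function is constant, it gives no information on the eigenfunctions. Our purpose is to decide when that can happen.

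\subsection{Non-concentration of eigenfunctions on geodesics}

Let $\ml{N}(\infty)$ be the set of \emph{quantum limits}, namely the weak-$\star$ limits of $|u|^2\operatorname{vol}_g$ along sequences of solutions of~\eqref{e:eigen} with $\lambda\to\infty$. It is contained in the closed convex hull $\ml{N}_g$ of the normalized length measures $\delta_\gamma$ of the geodesics. We call a geodesic $\gamma$ \emph{charged} if $\nu(\gamma)>0$ for some $\nu\in\ml{N}(\infty)$.

For constant $V$, one has $\ml{N}(\infty)=\ml{N}_g$ on round spheres (Jakobson and Zelditch~\cite{JaZe99}) and on every CROSS (Maci\`a~\cite{Ma08}). Maci\`a and Rivi\`ere~\cite[Theorem~1.1]{MR16} showed that a CROSS has uncharged geodesics if the Radon transform $\ml{I}_g(V):\gamma\mapsto\delta_\gamma(V)$ is not constant. This excludes the odd potentials on spheres. They later treated these~\cite{MR19} under the assumption that a second-order average of $V$ is not constant. Our first result removes both assumptions.

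\begin{theo}\label{t:cross}
Let $(M,g)$ be a CROSS of dimension $d\geq2$ and let $V\in\ml{C}^\infty(M,\IR)$ be non-constant. Then there is a non-empty open set of uncharged geodesics. If $V$ is real-analytic, this set can be taken dense and of full measure. In particular, for smooth potentials,
$$\ml{N}(\infty)=\ml{N}_g\quad\Longleftrightarrow\quad V\text{ is constant}.$$
\end{theo}

We turn to Zoll metrics on $\IS^2$, with $V=0$. Those of revolution have the form $g_\sigma=(1+\sigma(\cos\vartheta))^2d\vartheta^2+\sin^2\vartheta\,d\phi^2$, where $\sigma$ is odd and $\sigma(1)=0$. Uncharged geodesics were found in~\cite[Theorem~1.4]{MR16} for the metrics $g_\sigma$ with $\sigma'(0)\neq0$; see also the discussion in~\cite{HPT}. Our second result requires no symmetry. We write $K$ for the Gauss curvature.

\begin{theo}\label{t:zoll}
Let $g$ be a smooth Zoll metric on $\IS^2$ with $K\not\equiv1$, and let $V=0$. Assume one of the following:
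\begin{enumerate}
\item $g$ is real-analytic;
\item there is no closed geodesic along which $K-1$ vanishes to infinite order;
\item $g$ is of revolution.
\end{enumerate}
Then there is a non-empty open set of uncharged geodesics, so that $\ml{N}(\infty)\neq\ml{N}_g$. In case~(1), this set can be taken dense and of full measure.
\end{theo}

\subsection{An application to inverse spectral theory}

Yau~\cite{Ya93} asked whether the round metric on $\IS^2$ is determined, up to scale, by the multiplicities of its eigenvalues. The answer is positive among surfaces of revolution (Engman~\cite{En92}, Zelditch~\cite{Ze96}). Zelditch also proved that any metric with these multiplicities is Zoll. He notes in~\cite[\S1.1]{Ze14} that even deformations of the round metric preserving the multiplicities had not been ruled out.

\begin{theo}\label{t:yau}
Let $g$ be a real-analytic metric on $\IS^2$ whose distinct Laplace eigenvalues have multiplicities $1,3,5,\dots$. Then $g$ has constant curvature.

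If $g$ is only smooth, then after rescaling it is a Zoll metric for which $K-1$ vanishes to infinite order along some closed geodesic.
\end{theo}

\begin{rema}
We do not prove Theorem~\ref{t:zoll}, or the first part of Theorem~\ref{t:yau}, for all smooth metrics. The case left open is that of Zoll metrics which are not of revolution and are round to infinite order along a closed geodesic. Finite order of vanishing is used only in paragraphs~\ref{ss:near} and~\ref{ss:end}.
\end{rema}

\section{Main results: non-constancy of the effective Hamiltonians}

\subsection{Effective Hamiltonians}

Let $\varphi^t$ be the Hamiltonian flow of $\|\xi\|$ on $T^*M\setminus0$. Its generator is $X=\{\|\xi\|,\cdot\}$, where $\{f_1,f_2\}=\partial_\xi f_1\cdot\partial_xf_2-\partial_xf_1\cdot\partial_\xi f_2$. The space $\ml{G}=S^*M/\varphi^t$ of oriented geodesics is a connected symplectic manifold, and $\Pi:S^*M\to\ml{G}$ denotes the projection. We write $\Psi^j$ for the classical pseudodifferential operators of order $j$.

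Throughout, $A\in\Psi^1$ is a selfadjoint operator with principal symbol $\|\xi\|$ such that $e^{2i\pi A}$ is a scalar. On a CROSS we can choose it so that $A^2+\Delta_g$ is a constant~\cite[8.8]{Be78}. On a Zoll surface we can choose it so that $A^2+\Delta_g$ lies in $\Psi^0$ and commutes with $A$~\cite{CdV79}. The next statement is the mechanism found in~\cite{MR16,MR19}. Its short proof is recalled in Section~\ref{s:av}.

\begin{prop}\label{p:mech}
Let $R\in\Psi^{-j}$, $j\geq0$, be selfadjoint, and let $J\in\ml{C}^\infty(\ml{G})$ be the average of its principal symbol over the orbits in $S^*M$. Let $\nu$ be a quantum limit of $A^2+R$. If $dJ\neq0$ at both orientations of a geodesic $\gamma$, then $\nu(\gamma)=0$.
\end{prop}

\subsection{Odd potentials on the sphere}

Let $W$ be a smooth, real, odd function on $\IS^d\subset\IR^{d+1}$. For a great circle $\gamma$, let $w(t)$ be the component of $\nabla W(\gamma(t))$ orthogonal to the plane of $\gamma$. It is $\pi$-periodic, so $w(t)=\sum_{n\text{ even}}w_ne^{int}$. Set
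\begin{equation}\label{e:JW}
J_W(\gamma):=\delta_\gamma(W^2)+\sum_{n\text{ even}}\frac{|w_n|^2}{n^2-1}.
\end{equation}

\begin{prop}\label{p:odd}
Let $d\geq2$.

\noindent i) There is a skew-adjoint $S\in\Psi^{-1}$ such that $e^S(A^2+W)e^{-S}=A^2+R$, where $R\in\Psi^{-2}$ has averaged principal symbol $J_W/4$.

\noindent ii) If $J_W$ is constant, then $W=0$.
\end{prop}

Part i) is the normal form of Guillemin~\cite{Gu78} and Uribe~\cite{Ur85}, also used in~\cite{MR19}. The non-vanishing of this second-order term was studied in~\cite{Gu78} and, on $\IS^2$, by Widom~\cite{Wi79}. For $d=2$ the mean of $J_W$ is zero, so that ii) amounts to non-vanishing, and we claim no novelty in that case.

\subsection{Zoll surfaces}

Let $g$ be a Zoll metric on $\IS^2$ and $\gamma\in\ml{G}$. Write $K(t)=K(\gamma(t))$, and let $a(t)=dK(\gamma'(t)^\perp)$ be the normal derivative of the curvature. A \emph{Jacobi field} will mean a solution of $y''+Ky=0$. Let $y_1,y_2$ be those with Cauchy data $(1,0)$ and $(0,1)$.

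We use the following theorem of Zelditch~\cite[Theorem~3]{Ze97}; see also~\cite{Ze96} and~\cite[\S3.4]{MR16}. \emph{The principal symbol of $-\Delta_g-A^2$ is a non-zero universal multiple of}
\begin{equation}\label{e:q0}
q_0(\gamma):=\frac1{8\pi}\int_0^{2\pi}\left(K+\frac13\,ay_1^3\int_0^tay_2^3\,ds-ay_1^2y_2\int_0^tay_1y_2^2\,ds\right)dt.
\end{equation}
The core of the article is the following rigidity statement.

\begin{theo}\label{t:q0}
Let $g$ be a smooth Zoll metric on $\IS^2$ for which $q_0$ is constant. Then $K-1$ vanishes to infinite order along some closed geodesic. If $g$ is real-analytic or of revolution, then $K\equiv1$.
\end{theo}

In Section~\ref{s:dec} we write $\frac14-q_0$ as a sum of two functions of mean zero. If $q_0$ is constant, at least one of them is non-positive on each geodesic. In Section~\ref{s:conj} we show that either inequality constrains the distance to the first conjugate point. In Section~\ref{s:top} an Euler characteristic count shows that these two constraints cannot cover $\ml{G}$. Section~\ref{s:proof} deals with the geodesics on which both constraints degenerate.

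\subsection{Proof of Theorems~\ref{t:cross}, \ref{t:zoll} and~\ref{t:yau}}

The functions $\ml{I}_g(V)$, $J_W$ and $q_0$ do not depend on the orientation of $\gamma$ (for $q_0$, see Proposition~\ref{p:dec}). They are real-analytic when the data are. A non-constant smooth function on $\ml{G}$ has a non-empty open set of regular points, which is dense and of full measure in the analytic case. For Theorems~\ref{t:cross} and~\ref{t:zoll}, it is thus enough to apply Proposition~\ref{p:mech} with a non-constant $J$.

Let $M$ be a CROSS. If $\ml{I}_g(V)$ is not constant, take $R=2V$. Otherwise we may subtract a constant from $V$ and assume $\ml{I}_g(V)=0$. By Funk's theorem~\cite{He99}, a function on $\IS^2$ with vanishing Radon transform is odd. If $M$ is not a sphere, each of its points lies on a totally geodesic round $\IR P^2$, so $V=0$, which is excluded. Hence $M=\IS^d$ and $W=2V$ is odd and non-zero. Since $e^S-1$ is compact, conjugation by $e^S$ does not change the quantum limits. Proposition~\ref{p:odd} then gives Theorem~\ref{t:cross}.

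Theorem~\ref{t:zoll} follows from Theorem~\ref{t:q0}, with $R=-\Delta_g-A^2$.

Finally, Zelditch~\cite{Ze96} proved that a smooth metric on $\IS^2$ with multiplicities $1,3,5,\dots$ is Zoll, has one eigenvalue in each high cluster, and has constant $q_0$; see also~\cite[\S1.1]{Ze14}. Theorem~\ref{t:yau} therefore follows from Theorem~\ref{t:q0}.\qed

\section{Averaging and odd potentials}\label{s:av}

\subsection{Proof of Proposition~\ref{p:mech}}

Let $(v_n)$ be a sequence of eigenfunctions giving $\nu$. After extraction, it has a microlocal defect measure $\mu$. This is a $\varphi^t$-invariant probability measure on $S^*M$ that projects to $\nu$. For $f\in\ml{C}^\infty(\ml{G})$, Weinstein's average~\cite{We77}
$$B:=\frac1{2\pi}\int_0^{2\pi}e^{itA}\operatorname{Op}(\|\xi\|^{j+1}f)e^{-itA}dt$$
commutes with $A$ and has principal symbol $\|\xi\|^{j+1}f$. Hence $\langle[R,B]v_n,v_n\rangle=0$, with $[R,B]\in\Psi^0$. Passing to the limit and averaging along $\varphi^t$ gives $\mu(\{J,f\})=0$.

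So $\Pi_*\mu$ is invariant under the Hamiltonian flow of $J$, and it has no atom at a regular point of $J$. Distinct geodesics meet in finite sets, so $\nu(\gamma)$ is the mass that $\Pi_*\mu$ gives to the two orientations of $\gamma$.\qed

\subsection{Proof of Proposition~\ref{p:odd}}

Call an operator odd if it anticommutes with the antipodal map. The cotangent lift of this map is $\varphi^\pi$, so the principal symbol $e$ of an odd operator satisfies $e\circ\varphi^\pi=-e$. The function
$$\tau_e:=-\frac12\int_0^\pi e\circ\varphi^t\,dt$$
then solves $X\tau_e=e$. If $E\in\Psi^{-j}$ is odd and selfadjoint with symbol $e$, choose an odd skew-adjoint $S_E$ with symbol $i\tau_e/(2\|\xi\|)$. Then $E-[A^2,S_E]$ is odd, selfadjoint and of order $-j-1$.

Three such steps, starting from $E=W$, give $S\in\Psi^{-1}$ with $[A^2,S]=W$ modulo $\Psi^{-3}$. Commutation with $S$ lowers the order by two, so
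$$e^S(A^2+W)e^{-S}=A^2+\tfrac12[S,W]\mod\Psi^{-3}.$$
With $\tau=\tau_W$, the principal symbol of $\frac12[S,W]$ on $S^*M$ is $\frac14(\{\tau,W\}-\tau XW)$. The average of $-\tau XW$ on $\gamma$ is $\delta_\gamma(W^2)$. Since $W\circ\varphi^t=W(x\cos t+\frac{\xi}{\|\xi\|}\sin t)$, we have $\{W\circ\varphi^t,W\}=\sin t\,\langle w(t),w(0)\rangle$ on $S^*M$. The average of $\{\tau,W\}$ on $\gamma$ is therefore
$$-\frac12\sum_{n\text{ even}}|w_n|^2\int_0^\pi\sin t\cos nt\,dt=\sum_{n\text{ even}}\frac{|w_n|^2}{n^2-1}.$$
This proves i).

For ii), let $\chi\in\ml{C}_c^\infty(0,\infty)$. The bracket $\{\tau,\chi(\|\xi\|)W\}$ has integral zero, that is,
$$\int_{T^*M}\chi(\|\xi\|)\{\tau,W\}=\int_{T^*M}\chi'(\|\xi\|)W^2.$$
As $\{\tau,W\}$ is homogeneous of degree $-1$, polar coordinates give $\int_{S^*M}\{\tau,W\}=(1-d)\int_{S^*M}W^2$. Hence
$$\int_{S^*M}J_W=(2-d)\int_{S^*M}W^2\leq0.$$
If $J_W$ is constant, it is thus non-positive.

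The only negative term in~\eqref{e:JW} is $-|w_0|^2$. Fix $x\in\IS^d$ and regard $w_0$ as a function of the direction of $\gamma$ at $x$. It is a tangent vector field on the unit sphere of $T_x\IS^d$, and it takes the same value at opposite directions. If it had no zero, $w_0/|w_0|$ would be an even self-map of $\IS^{d-1}$ homotopic to the identity. This is impossible, since even maps have even degree. So some geodesic $\gamma$ through $x$ has $w_0=0$. On it, $\delta_\gamma(W^2)\leq J_W(\gamma)\leq0$, and $W(x)=0$.\qed

\section{A decomposition of $q_0$}\label{s:dec}

From now on $M=\IS^2$ carries a Zoll metric. We use the frame $(X,H,U)$ of $S^*M$, the dual coframe $(\alpha,\beta,\psi)$ and the volume form $\Omega$ described in Appendix~\ref{a:geom}. Note that $a=HK$.

\subsection{An angular parameter along geodesics}

A complex Jacobi field $Y$ along $\gamma$ is \emph{normalized} if $\Im(\bar YY')=1$. We then write $Y=e^{i\theta}/h$ with $h>0$, so that $\theta'=h^2$. By Appendix~\ref{a:geom}, $\theta$ increases by $2\pi$ along $\gamma$. We use it as a parameter and denote $\theta$-derivatives by dots.

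For any function $G$ one has $(G/h)''=h^2(h\ddot G-G\ddot h)$. The case $G=e^{i\theta}$ gives the first formula below, and the second follows:
\begin{equation}\label{e:hill}
K=h^3(h+\ddot h),\qquad(\partial_t^2+K)(G/h)=h^3(\ddot G+G).
\end{equation}
Set $b:=ah^{-5}=\sum_nb_ne^{in\theta}$. For any $b\in L^2(\IR/2\pi\IZ)$, let
$$\ml{Q}(b):=2\pi\sum_{n\neq\pm1,\pm3}\frac{|b_n|^2}{(n^2-1)(n^2-9)}.$$
The kernel $\Gamma(t,s):=y_2(t)y_1(s)-y_1(t)y_2(s)$ equals $\Im(Y(t)\bar Y(s))$ for every normalized $Y$. Define
\begin{align*}
Q_1(\gamma)&:=2\pi-\int_0^{2\pi}K\,dt=2\pi-\int_0^{2\pi}(h^2-\dot h^2)\,d\theta,\\
Q_2(\gamma)&:=\frac16\iint_{0<s<t<2\pi}a(t)a(s)\Gamma(t,s)^3\,ds\,dt.
\end{align*}
Both are unchanged when $\gamma$ is reversed.

\begin{prop}\label{p:dec}
i) For every $\gamma$ and every normalized $Y$, one has $b_{\pm1}=b_{\pm3}=0$ and $Q_2(\gamma)=\ml{Q}(b)$. Moreover,
\begin{equation}\label{e:dec}
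q_0=\frac14-\frac1{8\pi}(Q_1+Q_2).
\end{equation}

\noindent ii) Both $Q_1$ and $Q_2$ have mean zero on $\ml{G}$. Hence $q_0$ is constant if and only if $Q_1+Q_2\equiv0$.
\end{prop}

\subsection{Proof of i)}

Choose a Riemannian metric on $\ml{G}$ with area form $\beta\wedge\psi$. A positive orthonormal basis of $T_\gamma\ml{G}$ gives the real and imaginary parts of a normalized $Y$, unique up to a unimodular constant. Thus $m:=Y'/Y$ is a smooth function on $S^*M$, and
$$Xm+m^2+K=0,\qquad\Im m=h^2.$$
Let $p:=Um$. Applying $U$ and $H$ to this Riccati equation and using~\eqref{e:comm}, we get
$$Hm=-(X+2m)p,\qquad(X+2m)Hm=Kp-a.$$
Hence $(X+2m)^2p+Kp=a$, which along $\gamma$ reads
\begin{equation}\label{e:p}
(\partial_t^2+K)(Y^2p)=aY^2.
\end{equation}
Write $p/h=\sum_nP_ne^{in\theta}$. By~\eqref{e:hill}, equation~\eqref{e:p} becomes $-(n+1)(n+3)P_n=b_n$. So $b_{-1}=b_{-3}=0$. Since $b$ is real, $b_1=b_3=0$, and then $P_1=P_3=0$. It follows that
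\begin{equation}\label{e:psq}
\int_\gamma p^2\,dt=2\pi\sum_nP_nP_{-n}=\ml{Q}(b).
\end{equation}
The vanishing of $b_{\pm1}$ and $b_{\pm3}$ says that $a$ is orthogonal to every product of three Jacobi fields, a fact already noted in~\cite{Ze96}. It therefore holds for every normalized $Y$.

For any such $Y$, with $\theta(0)=\theta_0$, we have $Q_2=\int b\Psi\,d\theta$, where
$$\Psi(\theta)=\frac16\int_{\theta_0}^\theta\sin^3(\theta-s)b(s)\,ds.$$
The function $\Psi$ is periodic and solves $\ml{L}\Psi=b$, with
$$\ml{L}:=(\partial_\theta^2+1)(\partial_\theta^2+9).$$
Hence $Q_2=\ml{Q}(b)$. Finally, the form $\iint_{s<t}f_1(t)f_2(s)$ is antisymmetric on functions of mean zero. Expanding $\Gamma^3$, we find that the last two terms of the integral in~\eqref{e:q0} add up to $-Q_2$. This is~\eqref{e:dec}.\qed

\subsection{Proof of ii)}

By the Gauss--Bonnet formula and Appendix~\ref{a:geom}, $\int K\Omega=8\pi^2=\int\Omega$. So $Q_1$ has mean zero. By~\eqref{e:psq}, it remains to show that $\int p^2\Omega=0$. We compute a Godbillon--Vey integral in two ways. The first computation is a complex version of Mitsumatsu's formula~\cite{Mi85}; for the second, compare~\cite{GeGo}.

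Let $\eta:=\psi-m\beta$ and $\omega:=-m\alpha+p\beta$. The structure equations~\eqref{e:struct} and the Riccati equation give
$$d\eta=\omega\wedge\eta,\qquad\omega\wedge d\omega=(-m^2+m\,Up-2p^2)\,\Omega.$$
Since $X$ and $U$ preserve $\Omega$,
\begin{equation}\label{e:gv}
\int\omega\wedge d\omega=\int(K-3p^2)\,\Omega.
\end{equation}
This integral does not change if we add an exact form to $\omega$. Nor does it change if we add $f\eta$: as $d\omega\wedge\eta=0$, the integrand changes by $-df\wedge d\eta$.

The real part of $\omega-d\log h$ vanishes on $X$, because $X\log h=-\Re m$. Since $\Im m>0$, every real form vanishing on $X$ can be written as $\Re(f\eta)$. So for a suitable $f$,
$$\omega-d\log h+f\eta=-i\chi,\qquad\chi\text{ real},\quad\chi(X)=h^2.$$
We have $d(\eta/h)=-i\chi\wedge\eta/h$, hence $d\chi\wedge\eta=d\chi\wedge\bar\eta=0$. Thus $d\chi=\kappa\,\beta\wedge\psi$, and $X\kappa=0$ since $d\chi$ is closed. Using twice that $\int_\gamma h^2dt=2\pi$, we obtain
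\begin{align*}
\int\omega\wedge d\omega&=-\int\chi\wedge d\chi=-\int\kappa h^2\Omega=-\int\kappa\,\Omega\\
&=-\int\alpha\wedge d\chi=-\int\chi\wedge d\alpha=\int h^2\Omega=\int\Omega.
\end{align*}
Comparison with~\eqref{e:gv} gives $\int p^2\Omega=0$.\qed

\begin{rema}
The relative sign in~\eqref{e:dec} is essential below. Here is a formal check of it, which is not part of the proofs. In coordinates where $g=dt^2+Y(t,s)^2ds^2$, Zelditch's invariant is a regularization of $\frac1{2\pi}\int Y^{1/2}\Delta_gY^{-1/2}dt$. With $Y$ complex, this integral is
$$\frac1{2\pi}\int\left(-\frac{m^2}4+\frac{5Y_s^2}{4Y^4}-\frac{Y_{ss}}{2Y^3}\right)dt=\frac1{8\pi}\int\left(K-\frac{Y_s^2}{Y^4}\right)dt,$$
where we differentiated $\int Y^{-2}dt=0$ twice in $s$. As $-Y_s$ solves the same equation~\eqref{e:p} as $Y^2p$, we recover~\eqref{e:dec}.
\end{rema}

\section{Two inequalities and the conjugate distance}\label{s:conj}

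For $z\in S^*M$, let $\rho(z)$ be the distance to the first conjugate point along the geodesic issued from $z$. Set
$$r:=\rho-\pi,\qquad\iota(z):=\varphi^{\rho(z)}(z).$$
The Jacobi fields vanishing at $\theta_0$ are the multiples of $\sin(\theta-\theta_0)/h$. So $\iota$ is the map $\theta\mapsto\theta+\pi$, and
\begin{equation}\label{e:r}
r(\theta)=\int_\theta^{\theta+\pi}h^{-2}-\pi.
\end{equation}
Hence $r$ is smooth, $\iota$ is a smooth free involution preserving each orbit, and $r\circ\iota=-r$.

To any $f\in\ml{C}^\infty(S^*M,\IR)$ we attach two open subsets of $\ml{G}$:
\begin{itemize}
\item $\ml{A}(f)$ is the set of orbits on which $f$ has exactly two zeros, both simple;
\item $\ml{B}(f)$ is the set of orbits on which $Hf+iUf$ does not vanish and has winding number $-2$.
\end{itemize}

\begin{prop}\label{p:AB}
Let $\gamma\in\ml{G}$.

\noindent i) If $Q_1(\gamma)\leq0$ and $K\not\equiv1$ on $\gamma$, then $\gamma\in\ml{A}(r)$.

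\noindent ii) If $Q_2(\gamma)\leq0$ and $a\not\equiv0$ on $\gamma$, then $\gamma\in\ml{B}(r)$.
\end{prop}

\subsection{The total curvature of a geodesic}

For any smooth positive function $h$ on $\IR/2\pi\IZ$, put
$$I(h):=\int_0^{2\pi}h^{-2},\qquad D(h):=\int_0^{2\pi}(h^2-\dot h^2),\qquad r_h(\theta):=\int_\theta^{\theta+\pi}h^{-2}-\frac{I(h)}2.$$
If $h$ is the support function of a convex body, $D/2$ and $I/2$ are the areas of the body and of its polar. The next lemma is then a planar Blaschke--Santal\'o inequality, close to that of Meyer and Pajor~\cite{MePa90}. We need it without convexity.

\begin{lemm}\label{l:santalo}
If $r_h$ has a multiple zero, then $I(h)D(h)\leq4\pi^2$. If equality holds and $I(h)=2\pi$, then $h^3(h+\ddot h)\equiv1$.
\end{lemm}

\begin{proof}
By scaling we may assume $I(h)=2\pi$. Define $K$ by~\eqref{e:hill}, and $t\in\IR/2\pi\IZ$ by $dt=h^{-2}d\theta$, with $t=0$ at the multiple zero $\theta_0$. Then $t=\pi$ at $\theta_0+\pi$, and $h(\theta_0+\pi)=h(\theta_0)$. So the solution $y=\sin(\theta-\theta_0)/(h(\theta_0)h)$ of $y''+Ky=0$ vanishes exactly at $t=0$ and $t=\pi$, with slopes $1$ and $-1$.

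We can thus write $y=e^f\sin t$, with $f$ smooth and periodic and $f(0)=f(\pi)=0$. Since $y''$ vanishes at these two points, so does $f'$. From $K=1-f''-f'^2-2f'\cot t$ we get
$$2\pi-\int K\,dt=\int\left(f'^2+\frac{2f}{\sin^2t}\right)dt.$$
Let $\tilde y$ be a solution with $\tilde yy'-\tilde y'y=1$; it is periodic by~\eqref{e:hill}. The poles of $\tilde y/y$ have residue $1/y'^2=1$, so $\cot t-\tilde y/y$ is smooth and periodic. Its derivative $(e^{-2f}-1)/\sin^2t$ therefore has integral zero. Adding it, we find
$$2\pi-D(h)=2\pi-\int K\,dt=\int\left(f'^2+\frac{e^{-2f}-1+2f}{\sin^2t}\right)dt.$$
The right side is non-negative. It vanishes only if $f=0$, and then $K\equiv1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:AB} i)]
Here $I(h)=2\pi\leq D(h)$ and $r=r_h$. By Lemma~\ref{l:santalo}, all the zeros of $r$ are simple. We count them by a deformation.

For $v\in\IC$ let $h_v:=h-\Re(\bar ve^{i\theta})$. The set $\ml{W}:=\{v:h_v>0\}$ is a bounded convex open neighborhood of $0$. On it, $D(h_v)=D(h)$. The function $I(h_v)$ is strictly convex, and it tends to $+\infty$ at $\partial\ml{W}$ by Fatou's lemma. So
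$$\ml{O}:=\{v\in\ml{W}:I(h_v)>2\pi\}$$
is the complement in $\ml{W}$ of a compact convex set. It is connected and has $0$ in its closure. By Lemma~\ref{l:santalo}, the zeros of $r_{h_v}$ are simple for all $v\in\ml{O}\cup\{0\}$. Their number is therefore constant on this set.

Let $\theta_*$ be a minimum point of $h$, and take $v=\ell\,h(\theta_*)e^{i\theta_*}$ with $\ell\uparrow1$. The limit of $h_v$ vanishes at $\theta_*$ and nowhere else. Hence $v\in\ml{O}$ for $\ell$ close to $1$, and $h_v^{-2}d\theta/I(h_v)$ converges to the Dirac mass at $\theta_*$. The zeros of $r_{h_v}$ thus approach $\{\theta_*,\theta_*+\pi\}$. On a fixed neighborhood of each of these two points, the derivative $h_v(\theta+\pi)^{-2}-h_v(\theta)^{-2}$ does not vanish. So there are at most two zeros. There are exactly two because $r_{h_v}(\theta+\pi)=-r_{h_v}(\theta)$.
\end{proof}

\subsection{The normal derivative of the curvature}

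For $b\in\ml{C}^\infty(\IR/2\pi\IZ,\IR)$, set
$$\zeta_b(\theta):=\int_0^\pi b(\theta+s)\sin^2s\;e^{is}\,ds.$$

\begin{lemm}\label{l:wind}
Suppose that $b\not\equiv0$, $b_{\pm1}=b_{\pm3}=0$ and $\ml{Q}(b)\leq0$. Then $\zeta_b$ does not vanish and has winding number $-2$.
\end{lemm}

\begin{proof}
Let $\Phi$ be the $\pi$-periodic solution of $\ml{L}\Phi=\sum_{n\text{ even}}b_ne^{in\theta}$. The integral $\int_0^\pi e^{ins}\sin^3s\,ds$ equals $12/((n^2-1)(n^2-9))$ for even $n$, and it vanishes for odd $n$ with $|n|\geq5$. Hence $\Im\zeta_b=12\Phi$. An integration by parts gives $\Im\dot\zeta_b=-3\Re\zeta_b$. Thus
$$\zeta_b=4i(3\Phi+i\dot\Phi).$$
The odd modes of $b$ contribute positively to $\ml{Q}(b)$. So $\Phi\not\equiv0$ and $E(\Phi):=\int_0^{2\pi}\Phi\,\ml{L}\Phi\leq0$.

We claim that a non-zero smooth $\pi$-periodic function $\Phi$ with a multiple zero has $E(\Phi)>0$. Place the zero at $0$ and write $\Phi=u\sin^2\theta$, with $u$ smooth and $\pi$-periodic. On $(0,\pi)$ we have
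$$\ml{L}=(\partial+3\cot\theta)(\partial+\cot\theta)(\partial-\cot\theta)(\partial-3\cot\theta),$$
since both sides are monic of order four and annihilate the cubic forms in $(\cos\theta,\sin\theta)$. Moreover, $(\partial-\cot\theta)(\partial-3\cot\theta)\Phi=(\ddot u+u)\sin^2\theta$. We integrate by parts twice. The boundary terms are $O(\sin^3\theta)$, so
$$E(\Phi)=2\int_0^\pi(\ddot u+u)^2\sin^4\theta\,d\theta.$$
This is positive, because $\ddot u+u=0$ has no non-zero $\pi$-periodic solution. The claim follows.

The form $E$ is diagonal in the Fourier basis and is negative only on the modes $\pm2$. The component $\Phi^-$ of our $\Phi$ on these modes is therefore non-zero. For $0\leq s\leq1$, the function $\Phi_s=\Phi^-+s(\Phi-\Phi^-)$ is non-zero and satisfies $E(\Phi_s)\leq0$. By the claim, $3\Phi_s+i\dot\Phi_s$ never vanishes. For $s=0$ it is, up to translation and a factor, $3\cos2\theta-2i\sin2\theta$, whose winding number is $-2$.
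\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:AB} ii)]
Let $z$ be the point of $\gamma$ with parameter $\theta_0$, and measure $t$ from $z$. Move $z$ in the direction $y(0)H+y'(0)U$, where $y$ is a Jacobi field. The first variation of $K(t)$ is then $ay$.

Let $y_0=\sin(\theta-\theta_0)/h$, and keep its Cauchy data at $t=0$ fixed. Its variation solves $(\partial_t^2+K)\delta y_0=-ayy_0$. Multiply by $y_0$ and integrate over $[0,\rho]$. This gives
$$\delta\rho=-\frac{\delta y_0(\rho)}{y_0'(\rho)}=-\frac1{y_0'(\rho)^2}\int_0^\rho ayy_0^2\,dt,\qquad y_0'(\rho)=-h(\theta_0+\pi).$$
For $y=\Re(\bar ve^{i(\theta-\theta_0)})/h$, the last integral is $\Re(\bar v\zeta_b(\theta_0))$. By~\eqref{e:frame}, the vectors $H$ and $U$ correspond to $v=h+i\dot h$ and $v=i/h$, evaluated at $\theta_0$. Hence
\begin{equation}\label{e:grad}
\begin{pmatrix}Hr\\Ur\end{pmatrix}=-\frac1{h(\theta+\pi)^2}\begin{pmatrix}h&\dot h\\0&1/h\end{pmatrix}\begin{pmatrix}\Re\zeta_b\\\Im\zeta_b\end{pmatrix}.
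\end{equation}
The upper triangular matrices with positive diagonal form a contractible group. So Lemma~\ref{l:wind} shows that $Hr+iUr$ does not vanish and has winding number $-2$.
\end{proof}

\section{A topological obstruction}\label{s:top}

\begin{prop}\label{p:top}
If $f\in\ml{C}^\infty(S^*M,\IR)$ satisfies $f\circ\iota=-f$, then $\ml{A}(f)\cup\ml{B}(f)\neq\ml{G}$.
\end{prop}

\begin{proof}
Suppose that $\ml{A}(f)\cup\ml{B}(f)=\ml{G}$. Then $0$ is a regular value of $f$, and $\Sigma:=f^{-1}(0)$ is a closed orientable surface. We first show that its Euler characteristic is $8$.

The compact sets $\ml{G}\setminus\ml{A}(f)$ and $\ml{G}\setminus\ml{B}(f)$ are disjoint. A regular level of a function separating them splits $\ml{G}$ into compact surfaces $\ml{G}_1\subset\ml{A}(f)$ and $\ml{G}_2\subset\ml{B}(f)$ with a common boundary. Above $\ml{G}_1$, the surface $\Sigma$ consists of two disjoint sections $s_\pm$ of $\Pi$, on which $\pm Xf>0$.

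Put $F:=Hf+iUf$. The vector field
$$T:=(Uf)H-(Hf)U$$
is tangent to $\Sigma$ and has no zero above $\ml{G}_2$. Use $\Pi$ to identify $s_\pm(\ml{G}_1)$ with $\ml{G}_1$. The vectors $d\Pi(H),d\Pi(U)$, taken along $s_\pm$, form a positive frame of $T\ml{G}_1$. In this frame $T$ has complex coordinate $-iF\circ s_\pm$. So the total index of $T$ on $s_\pm(\ml{G}_1)$ is
$$\int_{\partial\ml{G}_1}s_\pm^*\Lambda=-\int_{\partial\ml{G}_2}s_\pm^*\Lambda,\qquad\Lambda:=\frac1{2\pi}\,d\arg F.$$
The form $\Lambda$ is closed on $\Pi^{-1}(\ml{G}_2)$, and its integral over each orbit there is $-2$.

By Appendix~\ref{a:geom}, $S^*M$ is the oriented bundle of tangent directions of the sphere $\ml{G}$. So $s_\pm$ extends to a direction field on $\ml{G}$ with finitely many singularities, all interior to $\ml{G}_2$, whose indices add up to $2$. Stokes' formula gives $\int_{\partial\ml{G}_2}s_\pm^*\Lambda=2\cdot(-2)$. Each of the two sections thus carries total index $4$. By the Poincar\'e--Hopf theorem, $\Sigma$ has Euler characteristic $8$.

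In particular, some component $\Sigma_0$ of $\Sigma$ is a sphere. The field $T$ vanishes at some point $z\in\Sigma_0$, which must lie above $\ml{G}_1$. The orbit of $z$ meets $\Sigma$ exactly at $z$ and $\iota(z)$, and it does so transversally. Since $H^1(S^*M;\IZ)=0$, the sphere $\Sigma_0$ separates $S^*M$ into two pieces $N_1$ and $N_2$. The orbit therefore crosses $\Sigma_0$ an even number of times. Hence $\iota(z)\in\Sigma_0$, and $\iota(\Sigma_0)=\Sigma_0$.

As $\iota$ changes the sign of $f$, it exchanges the two sides of $\Sigma_0$. So $N_1$ and $N_2$ are diffeomorphic, and the Mayer--Vietoris sequence gives
$$\IZ/2\IZ\cong H_1(S^*M;\IZ)\cong H_1(N_1;\IZ)\oplus H_1(N_1;\IZ).$$
This is impossible.
\end{proof}

\section{Rigidity: proof of Theorem~\ref{t:q0}}\label{s:proof}

Assume that $q_0$ is constant, so that $Q_1+Q_2\equiv0$. Consider the compact set
$$\ml{Z}:=\{\gamma\in\ml{G}:K\equiv1\text{ and }a\equiv0\text{ on }\gamma\}.$$
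If $K\equiv1$ or $a\equiv0$ on $\gamma$, then one of $Q_1(\gamma),Q_2(\gamma)$ vanishes, and hence both do. In all cases, one of them is non-positive. Proposition~\ref{p:AB} therefore gives
\begin{equation}\label{e:cover}
\ml{G}\setminus\ml{Z}\subset\ml{A}(r)\cup\ml{B}(r).
\end{equation}
Suppose, for a contradiction, that $K-1$ does not vanish to infinite order along any closed geodesic.

\subsection{Behavior near $\ml{Z}$}\label{ss:near}

Let $\gamma_0\in\ml{Z}$. In Fermi coordinates $(s,y)$ along $\gamma_0$,
$$K-1=k(s)y^N+O(|y|^{N+1}),\qquad N\geq2,\quad k\not\equiv0.$$
For small $v\in\IC$, let $\gamma_v$ be the nearby geodesic with $s(0)=0$ and $y(0)+iy'(0)=v$. This defines a chart of $\ml{G}$ near $\gamma_0$. For $0\leq t\leq2\pi$, the coordinates of $\gamma_v(t)$ are
$$s=t+O(|v|),\qquad y=\Re(\bar ve^{it})+O(|v|^2).$$
Write $v=|v|e^{i\phi}$. Along $\gamma_v$ we obtain
$$K-1=O(|v|^N),\qquad a=|v|^{N-1}b^\phi(t)+O(|v|^N),$$
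where $b^\phi(t):=Nk(t)\cos^{N-1}(t-\phi)$ is not identically zero.

On $\gamma_v$, take the normalized field with $Y(0)=1$ and $Y'(0)=i$. Then $\theta-t$, $h-1$ and $\dot h$ are $O(|v|^N)$. So $b=|v|^{N-1}b^\phi(\theta)+O(|v|^N)$ and, by~\eqref{e:r},
\begin{equation}\label{e:small}
|r|+|Xr|=O(|v|^N)\quad\text{on }\gamma_v.
\end{equation}
The identity $\int h^{-2}d\theta=2\pi$ gives $\int(h-1)\,d\theta=O(|v|^{2N})$, and so $Q_1(\gamma_v)=O(|v|^{2N})$. Hence $\ml{Q}(b)=-Q_1(\gamma_v)=O(|v|^{2N})$.

Let $|v|\to0$ with $\phi$ fixed. We find that $b^\phi$ has no modes $\pm1,\pm3$ and that $\ml{Q}(b^\phi)=0$. So Lemma~\ref{l:wind} applies to every $b^\phi$. By compactness in $\phi$ and~\eqref{e:grad}, there are $c,\delta>0$ such that
\begin{equation}\label{e:large}
\gamma_v\in\ml{B}(r)\quad\text{and}\quad|Hr+iUr|\geq c|v|^{N-1}\text{ on }\gamma_v,\qquad0<|v|<\delta.
\end{equation}
In particular $a\not\equiv0$ on these geodesics. Thus $\gamma_0$ is isolated in $\ml{Z}$, and $\ml{Z}$ is finite.

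\subsection{A perturbation of the conjugate distance}\label{ss:end}

On the orbits in $\ml{Z}$ one has $\iota=\varphi^\pi$. Choose $f_0\in\ml{C}^\infty(S^*M,\IR)$ equal to $\cos t$ on each of them, and set
$$f_1:=f_0-f_0\circ\iota,\qquad r_\eps:=r+\eps f_1.$$
Then $r_\eps\circ\iota=-r_\eps$ and $\ml{Z}\subset\ml{A}(f_1)$. We show that $\ml{A}(r_\eps)\cup\ml{B}(r_\eps)=\ml{G}$ for small $\eps>0$.

Outside the discs $\{|v|<\delta\}$ around the points of $\ml{Z}$, this follows from~\eqref{e:cover} and compactness, since both conditions are open in the $\ml{C}^1$ topology. Inside such a disc, let $C:=\sup|Hf_1+iUf_1|$ and distinguish two cases.
\begin{itemize}
\item If $c|v|^{N-1}>C\eps$, then $\gamma_v\in\ml{B}(r_\eps)$ by~\eqref{e:large}.
\item If $c|v|^{N-1}\leq C\eps$, then $v$ tends to $0$ with $\eps$. By~\eqref{e:small}, $\eps^{-1}r_\eps=f_1+O(|v|)$ in $\ml{C}^1(\gamma_v)$. So $\gamma_v\in\ml{A}(r_\eps)$ for small $\eps$.
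\end{itemize}
This contradicts Proposition~\ref{p:top}. Hence $K-1$ vanishes to infinite order along some closed geodesic. If $g$ is real-analytic, it follows that $K\equiv1$.

\subsection{Surfaces of revolution}

Let $g$ be of revolution and let $\gamma$ be a meridian. By reflection symmetry, $a\equiv0$ on $\gamma$. So $Q_2(\gamma)=0$, and hence $Q_1(\gamma)=0$.

The rotations induce a Jacobi field along $\gamma$. It vanishes exactly at the two poles, which are at distance $\pi$, with slopes $1$ and $-1$. So $r$ vanishes at the poles and $h$ takes the same value at both. By~\eqref{e:r}, $r$ has a multiple zero. The equality case of Lemma~\ref{l:santalo} gives $K\equiv1$ on $\gamma$, and therefore on $M$.\qed

\begin{rema}
For $g_\sigma$ with $\sigma\not\equiv0$, formula~\eqref{e:dec} gives $q_0<\frac14$ on the meridians and $q_0=\frac14(1-\sigma'(0)^2)$ on the equator. These values differ from those stated in \S3.4 of the preprint version of~\cite{MR16}. The theorem deduced there remains true, as a case of Theorem~\ref{t:zoll}.
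\end{rema}

\appendix
\section{Geometry of $S^*M$ for a Zoll surface}\label{a:geom}

We collect some standard facts; see~\cite{Be78}. Orient $M=\IS^2$ and identify $S^*M$ with the unit tangent bundle. Let $U$ generate the rotations of the fibers and let $H:=[U,X]$. Then
\begin{equation}\label{e:comm}
[U,X]=H,\qquad[U,H]=-X,\qquad[X,H]=KU.
\end{equation}
The coframe $(\alpha,\beta,\psi)$ dual to $(X,H,U)$ satisfies
\begin{equation}\label{e:struct}
d\alpha=\psi\wedge\beta,\qquad d\beta=-\psi\wedge\alpha,\qquad d\psi=-K\alpha\wedge\beta.
\end{equation}
The three vector fields preserve $\Omega:=\alpha\wedge\beta\wedge\psi$.

A field $yH+y'U$ along an orbit is $\varphi^t$-invariant exactly when $y''+Ky=0$. This identifies $T_\gamma\ml{G}$ with the space of real Jacobi fields along $\gamma$, all of which are $2\pi$-periodic. The form $\beta\wedge\psi=-d\alpha$ descends to an area form on $\ml{G}$, given by the Wronskian. We use it to orient $\ml{G}$.

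Since $S^*M$ is diffeomorphic to $\IR P^3$, the oriented surface $\ml{G}$ has finite fundamental group and is a sphere. Since $H_1(S^*M;\IZ)=\IZ/2\IZ$, the circle bundle $\Pi$ has Euler number $\pm2$. As $\alpha$ is a connection form, $\ml{G}$ has area $4\pi$ and $\int\Omega=8\pi^2$. This is Weinstein's volume formula~\cite{We74}.

Let $Y=e^{i\theta}/h$ be a normalized Jacobi field along $\gamma$. The map $v\mapsto\Re(\bar vY)$ is an orientation-preserving isomorphism from $\IC$ to $T_\gamma\ml{G}$. At the point of parameter $\theta$, it gives
\begin{equation}\label{e:frame}
d\Pi(H)=(h+i\dot h)e^{i\theta},\qquad d\Pi(U)=ie^{i\theta}/h.
\end{equation}
So $z\mapsto\IR_+d\Pi(U_z)$ maps $S^*M$ to the bundle of tangent directions of $\ml{G}$. On each fiber it is an orientation-preserving covering of degree $n$, where $2\pi n$ is the increase of $\theta$. Such a map multiplies the Euler number by $n$. Both Euler numbers have absolute value $2$, so $n=1$ and the map is a diffeomorphism.

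\end{document}
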